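# High-frequency scattering in three dimensions in almost linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the combined-field integral equation for sound-soft scattering at wavenumber $k$ by any smooth nontrapping obstacle in $\mathbb R^3$ can be solved to accuracy $k^{-L}$ in $O(k^{2+\varepsilon})$ operations, for every $L$ and every $\varepsilon>0$. The count includes quadrature, set-up and the solution of the linear system. The exponent 2 is optimal, whereas known conditioning estimates give the exponent $5/2$. The main new ingredient is a preconditioner built from triangular matrices, which handles all grazing rays with no assumption on the curvature.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be bounded and open, with $C^\infty$ boundary $\Gamma$, outward normal $\nu$ and connected exterior $\Omega^+$. Put
$$r=|x-y|,\qquad \Phi_z(r)=\frac{e^{izr}}{4\pi r},\qquad \beta(x,y)=\frac{(x-y)\cdot\nu(x)}{r^2}.$$
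Let $S_z$ be the operator on $\Gamma$ with kernel $\Phi_z$. The combined-field operator with coupling parameter $k$ is
$$A(z)=\tfrac12+K_z,\qquad K_z(x,y)=\Phi_z(r)\big[(izr-1)\beta-ik\big].$$
For an incident wave $u^i$, the sound-soft scattered field is $-\int_\Gamma\Phi_k\varphi\,ds$, where
$$A(k)\varphi=g \tag{1}$$
and $g=\partial_\nu u^i-iku^i$. The transpose of (1) is the Brakhage–Werner equation used in [1, 2].

We call $g$ *admissible* if $\|g\|_{C^m}\le c_mk^{m+1}$ for all $m$, with a fixed sequence $(c_m)$. This covers all incident waves that are uniformly bounded in a fixed neighbourhood of $\overline\Omega$. Such data have about $k^2$ degrees of freedom. The aim of fast integral-equation methods is to solve (1) in about that many operations.

### Previous results

*Discretization.* Bruno, Domínguez and Sayas [1] proved superalgebraic convergence of the Nyström method of Bruno and Kunyansky [2], for fixed $k$ and without the equivalent-source acceleration. Löhndorf and Melenk [5] analysed $hp$-Galerkin methods with $O(k^2)$ unknowns on analytic boundaries. Galkowski, Rachh and Spence [6] gave the first $k$-explicit analysis of a Nyström method, in two dimensions.

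*Applying the operator.* Directional fast multipole methods do this in almost linear time [3, 4].

*Solving the system.* Galkowski, Müller and Spence [7] proved that $O(k^{1/3})$ GMRES iterations suffice for analytic convex obstacles with positive curvature, and found this essentially sharp in experiments. For general nontrapping obstacles the condition number is $O(k^{1/2}\log k)$; see [8, §7]. Combined with fast multiplication, these bounds give total costs of about $k^{7/3}$ and $k^{5/2}$.

Analytic and directional preconditioners [9, 10] and butterfly direct solvers [11] perform well in practice, but I know of no proof of an almost linear total cost on general obstacles, even convex ones. Hybrid asymptotic methods [12] can be cheaper, but they require special incident waves and geometries.

### The result

Let $\Delta_D$ be the Dirichlet Laplacian in $\Omega^+$, and let $\chi\in C_c^\infty(\mathbb R^3)$ equal 1 near $\overline\Omega$. We measure the lifetime of waves near the obstacle by a number $\tau=\tau(k)$.

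**Hypothesis (H).** There is $P_0$ such that, for all large $k$, we have $1\le\tau\le k^{P_0}$, and $\chi(-\Delta_D-z^2)^{-1}\chi$ extends holomorphically from $\operatorname{Im}z>0$ to a neighbourhood of
$$\{|z-k|\le1,\ \operatorname{Im}z\ge-1/\tau\},$$
with $L^2$ operator norm at most $k^{P_0}$ on this set.

Every smooth nontrapping obstacle satisfies (H) with $\tau=1$, by the work of Vainberg and Melrose–Sjöstrand; see [13, §4.6]. Ikawa [14] proved (H) with bounded $\tau$ for unions of strictly convex bodies satisfying his no-eclipse and instability conditions. These obstacles do trap rays.

We count operations in exact arithmetic. An evaluation of $g$, of an elementary function, or of a fixed $k$-independent chart, normal or cutoff counts as one operation.

**Theorem.** *Assume (H), and let $\varepsilon,L>0$. There is a deterministic algorithm which, for all large $k$ and all admissible $g$, computes the solution of (1) at the $O(k^{2+\varepsilon})$ nodes of a Nyström grid, with maximum error at most $k^{-L}$. It uses*
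$$O(\tau k^{2+\varepsilon})\ \text{operations}\qquad\text{and}\qquad O(k^{2+\varepsilon})\ \text{memory},$$
*including all set-up. The Nyström interpolant of the output has error at most $k^{-L}$ on all of $\Gamma$. The same holds for the Brakhage–Werner equation.*

*In particular, the cost is $O(k^{2+\varepsilon})$ for every smooth nontrapping obstacle and for Ikawa's trapping obstacles.*

The exponent 2 cannot be lowered. The surface contains $ck^2$ disjoint discs of radius $1/k$, and for suitable $(c_m)$ each carries an admissible bump of height 1. An algorithm that reads fewer than $ck^2$ values of $g$ cannot distinguish one of these bumps from zero. Since $\|A(k)\|_{L^\infty\to L^\infty}\le Ck$, the two solutions differ by at least $c/k$.

The result is asymptotic. The constants depend on $\Omega,\varepsilon,L$ and $(c_m)$, and I have not tried to make them practical.

### Outline

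The operator $A(k)$ is large on waves that graze $\Gamma$. We treat these waves in four steps.

1. At the damped wavenumber $z_0\approx k+ik^\gamma$, the operator $A(z_0)$ is equivalent, up to factors $k^{O(\gamma)}$, to an accretive operator $\mu-ikS_{z_0}$.
2. A grazing wave moves in a definite direction along the surface. On such waves $-ikS_{z_0}$ agrees, up to an error small compared with $\mu$, with twice the lower triangular part of its Hermitian part.
3. This triangular operator is again accretive. It can be inverted by divide and conquer, at a cost that does not depend on its condition number.
4. A stable recursion of length $\tau k^{O(\gamma)}$ removes the damping.

Several tools come from earlier work. The surface quadrature and polar coordinates are from [1, 2]. Cutoffs with vanishing moments are due to Beale, Tlupova and collaborators; see [15]. They let us drop the polar quadrature used in [2]. Triangular splittings are used in rough-surface scattering [16, 17]. Section 4 adapts the butterfly algorithm [18, 19] and the Volterra solver of [20]. Section 5 uses a form of convolution quadrature [21].

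## 2. The Nyström method

### Conventions

Fix $0<\gamma\le1/10$ and let $\Lambda$ be the power of two in $[k^\gamma,2k^\gamma)$. Set
$$\lambda=\frac\Lambda k,\quad \ell=\frac1{k\Lambda},\quad \delta=\frac1{k\Lambda^2},\quad h=\frac1{k\Lambda^3},\quad \mu=\Lambda^2,\quad z_0=k+i\Lambda .$$

All estimates hold for sufficiently large $k$. Unmarked norms are $L^2(\Gamma)$ norms, their discrete versions, or the corresponding operator norms. A quantity is *negligible* if it is $O(k^{-n})$ for every $n$, and $\equiv$ denotes equality up to a negligible error. The letter $P$ denotes exponents that do not depend on the order $p$ introduced below. Constants $C$ may depend on $p$.

A family of functions or kernels is *resolved* if, for one $P$ and all $\alpha$,
$$|\partial^\alpha f|\le C_\alpha k^P\delta^{-|\alpha|}.$$
Since $h/\delta=1/\Lambda$, Poisson summation gives:

**(T)** The trapezoidal rule of step $h$ has negligible error on resolved functions supported in a fixed bounded subset of $\mathbb R$ or $\mathbb R^2$.

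Cover $\Gamma$ by the images of the interior of a closed square $U$, centred at 0, under finitely many charts $X_j$. We arrange that, after a rigid motion,
$$X_j(x)=(x,f_j(x)),\qquad |\nabla f_j|\le1/10\ \text{ on }U.$$
Let $J_j$ be the surface element. Take a partition of unity $\chi_j\ge0$ and cutoffs $\tilde\chi_j$, compactly supported in the interior of the $j$th chart, with $\tilde\chi_j=1$ near $\operatorname{supp}\chi_j$. Functions on a chart are identified with functions on $U$.

Let $Z=U\cap h\mathbb Z^2$. The nodes $x_i$ are the points $X_j(y)$ with $y\in Z$, and their weights are $\sigma_i=h^2\chi_j(y)J_j(y)$. There are $O(h^{-2})=O(k^2\Lambda^6)$ nodes. Vectors are indexed by the nodes of positive weight, with $\|v\|^2=\sum\sigma_i|v_i|^2$.

Let $R$ denote sampling at the nodes, and put $R^*v=\sum\sigma_iv_i\delta_{x_i}$. If $F$ has a smooth kernel and $c$ is a scalar, the Nyström matrix of $c+F$ is
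$$(c+F)_h=c+F_h,\qquad F_h=RFR^*.$$

**Lemma 1.** *Let $F,F'$ have resolved kernels and let $f$ be resolved.*

*(a) $F_hF'_h\equiv(FF')_h$ and $FR^*Rf\equiv Ff$, the latter uniformly on $\Gamma$.*

*(b) $\|F_h\|\le\|F\|+O(k^{-\infty})$.*

*(c) If $|c|$, $|c|^{-1}$ and $\|(c+F)^{-1}\|$ are polynomially bounded, then*
$$\|(c+F_h)^{-1}\|\le\|(c+F)^{-1}\|+2|c|^{-1}+O(k^{-\infty}).$$

*Proof.* Part (a) is (T).

For unit vectors $v$ and $\psi$, the functions $|FR^*v|^2$ and $|F^*\psi|^2$ are uniformly resolved. By (T),
$$\|RFR^*\|\equiv\|FR^*\|=\|RF^*\|\equiv\|F^*\|,$$
which gives (b).

For (c), write $(c+F)^{-1}=c^{-1}+F'$. The operator $F'=c^{-2}\big(F(c+F)^{-1}F-F\big)$ has a resolved kernel. By (a), $c^{-1}+F'_h$ inverts $c+F_h$ up to a negligible error. Now apply (b) to $F'$. ∎

### Removing the singularity

Fix an integer $p$ and a real function $\omega\in C_c^\infty([0,1))$, equal to 1 near 0, with
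$$\int_0^1\omega(t)t^m\,dt=0\qquad(0\le m<p).$$
To construct $\omega$, subtract from any cutoff a suitable polynomial times a bump supported in $(0,1)$.

Split $K_z=N_s+F_s$, where $N_s$ has kernel $\omega(r/s)K_z$. For $|z|\le2k$, $\operatorname{Im}z\ge-1$ and $\delta\le s\le1/k$,
$$|\partial^\alpha F_s(x,y)|\le C_\alpha k^3s^{-|\alpha|}. \tag{2}$$

**Lemma 2.** *For these $z$ and $s$, the norm of $N_s$ is $O(ks)$ on $L^2(\Gamma)$ and on each $C^m(\Gamma)$. If $\|\varphi\|_{C^m}\le b\ell^{-m}$ for $m\le p$, then $\|N_\delta\varphi\|_\infty\le Cb\Lambda^{-p}$. The same holds for the transposed kernel, and with $\beta$ replaced by 0.*

*Proof.* The $L^2$ bound follows from Schur's test, since $|K_z|\le Ck/r$.

Use polar coordinates $(t,\vartheta)$ about $x$ in a chart. By Taylor's formula, $r/t$ is smooth and positive for $t\ge0$, and $\beta(x,y)$ and $\beta(y,x)$ are smooth; cf. [1, §4]. We may therefore use $r$ in place of $t$. This gives
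$$N_s\varphi(x)=\int_0^{2\pi}\!\!\int_0^s\omega(r/s)\,e^{izr}\big[ka_1+(izr-1)a_2\big]\varphi(y)\,dr\,d\vartheta,$$
where $a_1,a_2,y$ are smooth functions of $(x,r,\vartheta)$ independent of $k$. Differentiating in $x$ gives the $C^m$ bounds.

For the second claim, expand the factor multiplying $\omega$ in powers of $r$. Its Taylor polynomial of degree $p-1$ contributes zero. Its $p$th derivative is $O(kb\ell^{-p})$, so the remainder contributes $O(k\delta\,b\,(\delta/\ell)^p)$. ∎

The Nyström method omits $N_\delta$:
$$\tilde A(z)=\tfrac12+F_\delta,\qquad A_h(z)=\tilde A(z)_h .$$
Put
$$\varrho=1+\frac1{\tau\Lambda^3},\qquad \mathbb D=\{z:|z-z_0|\le\Lambda\varrho\}.$$
The point $k$ lies in the interior of $\mathbb D$.

**Proposition 3.** *Assume (H). There is $P_1$ such that, for every sufficiently large $p$,*
$$\|A_h(z)^{-1}\|\le k^{P_1}\qquad(z\in\mathbb D). \tag{3}$$
*If $g$ is admissible, $\varphi$ solves (1) and $v=A_h(k)^{-1}Rg$, then*
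$$\|\varphi-2(g-F_\delta R^*v)\|_\infty\le k^{P_1}\Lambda^{-p}. \tag{4}$$

*Proof. Step 1: the resolvents.* Let $\Delta_I$ be the Laplacian in $\Omega$ with boundary condition $\partial_\nu u=iku$. For every smooth bounded domain, $\|(-\Delta_I-k^2)^{-1}\|\le C/k$ by [8, Theorem 1.8]. A Neumann series gives a bound of the same form for $(-\Delta_I-z^2)^{-1}$ when $|z-k|\le c_0$, with a fixed $c_0\le1$.

For $z\in\mathbb D$ we have
$$\operatorname{Im}z\ge-1/\tau,\qquad 2\Lambda\operatorname{Im}z\ge|z-k|^2-3/\Lambda .$$
So either $|z-k|\le c_0$ or $\operatorname{Im}z\ge c/\Lambda$. In the second case, Green's formula bounds the resolvents of both $-\Delta_I$ and $-\Delta_D$ by $1/\operatorname{Im}z^2$. With (H), it follows that the interior resolvent and the cut-off exterior resolvent are holomorphic and polynomially bounded on $\mathbb D$.

*Step 2: the operator $A(z)$.* For $g\in H^{1/2}(\Gamma)$, solve $(\Delta+z^2)u^-=0$ in $\Omega$ with $\partial_\nu u^--iku^-=g$. Let $u^+$ be the outgoing exterior solution with the same Dirichlet trace, and put $\varphi=\partial_\nu u^--\partial_\nu u^+$. Lifting the boundary data and using Step 1 and elliptic regularity shows that $g\mapsto\varphi$ is holomorphic on $\mathbb D$ and polynomially bounded from $H^{1/2}$ to $L^2$.

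When $\operatorname{Im}z>0$, the single-layer potential of $\varphi$ equals $u^\pm$, so $A(z)\varphi=g$. By analyticity this identity holds on $\mathbb D$. Thus $A(z)$ has dense range. It is Fredholm of index zero, hence invertible.

By Lemma 2, $Y=(\frac12+N_\ell)^{-1}$ is uniformly bounded on $L^2$ and on each $C^m$. We have
$$A^{-1}=Y-A^{-1}F_\ell Y=Y-YF_\ell A^{-1}. \tag{5}$$
The first identity and (2) give $\|A(z)^{-1}\|\le k^P$ on $\mathbb D$.

*Step 3: discretization.* By (2),
$$\|YF_\ell A^{-1}g\|_{C^m}\le C_mk^P\ell^{-m}\|g\|.$$
The second identity in (5) and Lemma 2 therefore give
$$\|N_\delta A^{-1}\|\le Ck\delta+Ck^P\Lambda^{-p}\le\tfrac12$$
when $p$ is large. Hence $\|\tilde A^{-1}\|\le2\|A^{-1}\|$, and Lemma 1(c) gives (3).

For admissible $g$, (5) also gives $\|\varphi\|_{C^m}\le C_mk^P\ell^{-m}$. By Lemmas 1(a) and 2,
$$\tfrac12\varphi+F_\delta R^*R\varphi-g=O(k^P\Lambda^{-p})\quad\text{uniformly on }\Gamma.$$
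Sampling this relation and using (3) gives $\|R\varphi-v\|=O(k^P\Lambda^{-p})$, with a larger $P$. Substituting back gives (4). ∎

## 3. The triangular preconditioner

This section applies to every smooth $\Gamma$ and does not use (H). Put
$$M=-ikS_{z_0},\qquad G(r)=-ik\Phi_{z_0}(r),\qquad H(r)=\operatorname{Re}G(r)=\frac{ke^{-\Lambda r}\sin kr}{4\pi r}.$$
The function $H(|x|)$ is continuous on $\mathbb R^3$. Its Fourier transform is $k\operatorname{Im}(|\xi|^2-z_0^2)^{-1}\ge0$, so it is positive definite.

Since $H$ is the kernel of $(M+M^*)/2$, the operator $\mu+M$ is invertible, and
$$\max\{\mu\|\varphi\|,\|M\varphi\|\}\le\|(\mu+M)\varphi\|\le\mu\big(\|\varphi\|+\|M\varphi\|\big). \tag{6}$$
For functions in a volume we write $\|u\|_1^2=\int(|\nabla u|^2+k^2|u|^2)$.

### Comparison of $A(z_0)$ and $M$

**Lemma 4.** *For all $\varphi\in L^2(\Gamma)$,*
$$c\big(\|\varphi\|+\|M\varphi\|\big)\le\|A(z_0)\varphi\|\le C\big(\|\varphi\|+\Lambda\|M\varphi\|\big).$$
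*The same holds for $\tilde A(z_0)$.*

*Proof.* We may take $\varphi$ smooth. Let $u$ be its single-layer potential at $z_0$, which decays exponentially, and write $\Omega^-=\Omega$. On $\Gamma$,
$$\varphi=\partial_\nu^-u-\partial_\nu^+u,\qquad A(z_0)\varphi=\partial_\nu^-u-iku,\qquad M\varphi=-iku.$$
Put $n_\pm=\|\partial_\nu^\pm u\|$, $s=\|\nabla_\Gamma u\|$ and $t=\|M\varphi\|$. Green's formula reads
$$\int_{\Omega^\pm}\big(|\nabla u|^2-z_0^2|u|^2\big)=\mp\int_\Gamma\partial_\nu^\pm u\,\bar u .$$
Its imaginary and real parts give $\Lambda\|u\|_{1,\Omega^\pm}^2\le2n_\pm t$. They also give $\operatorname{Im}\int_\Gamma\partial_\nu^-u\,\bar u\le0$, so
$$n_-^2+t^2\le\|A(z_0)\varphi\|^2\le2(n_-^2+t^2).$$

Let $V$ be a smooth compactly supported vector field equal to $\nu$ on $\Gamma$. Multiply $\Delta u+z_0^2u=0$ by $2V\cdot\nabla\bar u$, take real parts and integrate by parts. This gives the Rellich estimate
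$$\Big|n_\pm^2-s^2+\operatorname{Re}(z_0^2)\int_\Gamma|u|^2\Big|\le C\Lambda\|u\|^2_{1,\Omega^\pm}\le Cn_\pm t .$$
Thus $n_++t$, $n_-+t$ and $s+t$ are comparable. Since $\|\varphi\|\le n_++n_-$, the lower bound follows.

For the upper bound it remains to show $s\le C(\|\varphi\|+\Lambda t)$. Write $S_{z_0}=S_0+S'+S''$, where $S'$ has kernel $\omega(kr)(\Phi_{z_0}-\Phi_0)$.

The Laplace single layer $S_0$ maps $L^2$ to $H^1$. The kernel of $S'$ and its gradient are $O(k^2)$ and supported in $r\le1/k$. So $S':L^2\to H^1$ is uniformly bounded. The derivatives of order $m$ of the kernel of $S''$ are $O(k^{1+m})$.

Let $\Pi$ be the spectral projection of $-\Delta_\Gamma$ onto $[0,(k\Lambda)^2]$. The last bound shows that $(1-\Pi)S'':L^2\to H^1$ is negligible. Hence
$$s\le\|\nabla_\Gamma\Pi u\|+\|(1-\Pi)u\|_{H^1}\le\Lambda t+C\|\varphi\|.$$

Finally $\|N_\delta\|\to0$, so both bounds pass to $\tilde A(z_0)$. ∎

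### Definition of the preconditioner

Let
$$\mathcal C_1=\{\xi\in\mathbb R^2:\ \xi_1>\tfrac12,\ |\xi_2|<\tfrac45,\ |\xi|<2\},$$
and let $\mathcal C_2,\mathcal C_3,\mathcal C_4$ be its rotations through right angles. These sets cover the annulus $0.9\le|\xi|\le1.1$.

Choose $q_l\in C_c^\infty(\mathcal C_l)$ whose sum is 1 on this annulus, and put $q_0=1-\sum_{l=1}^4q_l$. Choose also $q_*\in C_c^\infty(\mathbb R^2)$ equal to 1 for $|\xi|\le2$. Write $q(D/k)$ for the Fourier multiplier with convolution kernel $k^2\check q(k\,\cdot)$. In the $j$th chart define
$$Q_{jl}=\tilde\chi_j\,q_l(D/k)\,\chi_j,\qquad\text{so that}\quad\sum_j\sum_{l=0}^4Q_{jl}=I.$$
Let $R_j$ be sampling on $X_j(Z)$, and define
$$\mathcal I_jv(x)=\tilde\chi_j(x)\,h^2\sum_{y\in Z}k^2\check q_*\big(k(x-y)\big)v(y).$$

Write $w\succ0$ if $w_1>0$, or if $w_1=0$ and $w_2>0$. Put $\theta(w)=2,1,0$ for $w\succ0$, $w=0$, $w\prec0$ respectively. Define a triangular matrix on $Z$ by
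$$(T_{j1}v)(x)=\sum_{y\in Z}\theta(x-y)\,H\big(|X_j(x)-X_j(y)|\big)\,v(y)\,h^2J_j(y).$$
Define $T_{j2},T_{j3},T_{j4}$ by rotating the ordering.

Give $\ell^2(Z)$ the weights $h^2J_j$. Since $\theta(w)+\theta(-w)=2$, the Hermitian part of $T_{jl}$ has kernel $H$ and is positive semidefinite. Therefore
$$\|(\mu+T_{jl})^{-1}\|\le1/\mu. \tag{7}$$
The preconditioner is
$$B=\sum_j\Big(\mu^{-1}Q_{j0}+\sum_{l=1}^4\mathcal I_j(\mu+T_{jl})^{-1}R_jQ_{jl}\Big).$$

**Proposition 5.** $\|(\mu+M)B-I\|\le C/\Lambda$.

The proof needs two lemmas. Fix a chart and omit $j$ from $X,J,\chi,\tilde\chi$. By symmetry it suffices to consider $l=0$ and $l=1$. Write $T=T_{j1}$.

Call a family of smooth functions *tempered* if each $C^m$ norm is polynomially bounded in $k$. By interpolation, a tempered family that is negligible in $L^2$ is negligible in every $C^m$.

We use the standard semiclassical calculus on $\Gamma$ with parameter $1/k$ [13, Appendix E]. Let $\mathcal W$ be the space of tempered families with wavefront set in $\operatorname{supp}\chi\times\operatorname{supp}q_1$. This means that $\operatorname{Op}(a)\varphi\equiv0$ for each fixed symbol $a$ of order zero whose support misses that set.

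Equivalently, $\varphi$ is negligible outside every fixed neighbourhood of $\operatorname{supp}\chi$, and $\varphi\equiv\tilde\chi q(D/k)\tilde\chi\varphi$ for every cutoff $q$ equal to 1 near $\operatorname{supp}q_1$. In particular $Q_{j1}g\in\mathcal W$ whenever $\|g\|\le1$. By (T),
$$\mathcal I_jR_j\varphi\equiv\varphi,\qquad\|R_j\varphi\|\equiv\|\varphi\|\qquad(\varphi\in\mathcal W). \tag{8}$$

**Lemma 6.** *The operator $(\mu+M)^{-1}$ maps $\mathcal W$ into $\mathcal W$.*

*Proof.* Let $(\mu+M)\varphi=g\in\mathcal W$. Split $M$ at scale $\ell$ and argue as in (5), using Lemma 2 and (6). This shows that $\varphi$ is tempered.

Suppose $v\in H^1(\mathbb R^3)$ satisfies
$$(-\Delta-z_0^2)v=f+(e+ik\mu^{-1}v)\,\delta_\Gamma .$$
Testing with $\bar v$ gives
$$\int_{\mathbb R^3}\big(|\nabla v|^2-z_0^2|v|^2\big)-\frac{ik}\mu\int_\Gamma|v|^2=\int_{\mathbb R^3}f\bar v+\int_\Gamma e\bar v .$$
The two imaginary contributions on the left have the same sign. So $\|v\|_1^2$ is at most $2k/\Lambda$ times the modulus of the right side. By the trace theorem,
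$$\|v\|_1\le2\Lambda^{-1}\|f\|_{L^2(\mathbb R^3)}+Ck\|e\|. \tag{9}$$

Let $u$ be the single-layer potential of $\varphi$. Then $\mu\varphi=g+iku$ on $\Gamma$. So (9) applies with $f=0$ and $e=g/\mu$, and $\|u\|_1$ is polynomially bounded.

Use normal coordinates $(y,t)$ near $\Gamma$, in which $\Delta=\partial_t^2+b(y,t)\partial_t+\Delta_{\Gamma_t}$. Let $a$ be as in the definition of $\mathcal W$. Let $\psi(t)$ be a cutoff with small support, equal to 1 near 0, and put $\mathfrak a=\psi(t)\operatorname{Op}(a)$. Then (9) applies to $v=\mathfrak au$, with
$$f=-[\Delta,\mathfrak a]u,\qquad e=\mu^{-1}\operatorname{Op}(a)g\equiv0 .$$

The commutator has the form $C_0\partial_t+kC_1$. Here $C_i$ is a tangential semiclassical operator of order $i$, microsupported in $\operatorname{supp}(\psi a)$. Let $\mathfrak a'$ be another operator of the same kind as $\mathfrak a$, whose symbol is 1 near $\operatorname{supp}(\psi a)$. Then $\|f\|_{L^2}\le C\|\mathfrak a'u\|_1+O(k^{-\infty})$, so
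$$\|\mathfrak au\|_1\le C\Lambda^{-1}\|\mathfrak a'u\|_1+O(k^{-\infty}).$$
Iterating any fixed number of times shows that $\|\mathfrak au\|_1$ is negligible. Hence $\mu\operatorname{Op}(a)\varphi=\operatorname{Op}(a)g+ik(\mathfrak au)|_\Gamma\equiv0$. ∎

**Lemma 7.** *(a) $\|MQ_{j0}\|\le C\Lambda$.*

*(b) There is an operator $E$ with $\|E\|\le C\Lambda$ and $E\mathcal W\subset\mathcal W$ such that*
$$TR_j\varphi\equiv R_j(M+E)\varphi\qquad(\varphi\in\mathcal W).$$

*Proof.* Write $r=|X(x)-X(x-w)|$ and $d=f_j(x)-f_j(x-w)$. Then $|d|\le|w|/10$ and $\nabla_wr=(w+d\,\nabla f_j(x-w))/r$. Consequently
$$\Big|\nabla_wr-\frac w{|w|}\Big|\le0.02,\qquad|\partial_x^\alpha\partial_w^{\alpha'}r|\le C|w|^{1-|\alpha'|}. \tag{10}$$
Split kernels into near and far parts using $\omega_0=\omega(|w|/\lambda)$ and $\omega_1=1-\omega_0$.

Applying a far part of $G$ or $\bar G$ to $\tilde\chi(y)e^{ik\xi\cdot y}$ produces an integrand
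$$e^{ik\xi\cdot x}\,a(w)\,e^{ik\Psi},\qquad\Psi=\pm r-\xi\cdot w .$$
The amplitude is supported in a bounded subset of $|w|\ge c\lambda$. Since $\Lambda\le1/\lambda$, it satisfies $|\partial^\alpha a|\le C_\alpha k^P\lambda^{-|\alpha|}$. Wherever a derivative of $\Psi$ is bounded away from zero, each integration by parts in that direction gains a factor $(k\lambda)^{-1}=\Lambda^{-1}$.

(a) Outside $X(U)$, the function $MQ_{j0}g$ is negligible because of the factor $e^{-\Lambda r}$. Inside, the near part has norm $O(k\lambda)=O(\Lambda)$ by Schur's test.

For the far part write
$$Q_{j0}g(y)=\tilde\chi(y)\int e^{ik\xi\cdot y}q_0(\xi)c(\xi)\,d\xi,\qquad\|c\|_{L^2}\le Ck\|g\|.$$
On $\operatorname{supp}q_0$ we have $|\xi|\le0.9$ or $|\xi|\ge1.1$, so (10) gives $|\nabla_w\Psi|\ge(1+|\xi|)/C$. The integral in $w$ is therefore $O(k^P\Lambda^{-n}(1+|\xi|)^{-n})$ for every $n$. Thus the far part is negligible.

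(b) Let $E$ be the difference of the near parts:
$$E\varphi(x)=h^2\sum_{w\in h\mathbb Z^2}\theta(w)\,\omega_0H(r)\,(J\tilde\chi\varphi)(x-w)-\int\omega_0G(r)\,(J\tilde\chi\varphi)(x-w)\,dw .$$
This is defined for every $x$ in the chart, and we extend it by zero. We have $|H|\le C\min(k^2,k/|w|)$ and $|G|\le Ck/|w|$. Minkowski's inequality gives $\|E\|\le Ck\lambda=C\Lambda$.

Up to a negligible change, any $\varphi\in\mathcal W$ has the form
$$\varphi(y)=\tilde\chi(y)\int e^{ik\xi\cdot y}c(\xi)\,d\xi, \tag{11}$$
where $c$ is polynomially bounded and supported in an arbitrarily small fixed neighbourhood of $\operatorname{supp}q_1$.

Each term of $E$ is a translation by $|w|\le\lambda\to0$, followed by a multiplication. By (10), each $x$-derivative of the multiplier costs at most $Ck|w|+C\le C\Lambda$. So $E\varphi$ is tempered and negligible away from $\operatorname{supp}\chi$.

To locate its frequencies, insert (11) into the Fourier transform of $E\varphi$ at $k\eta$. Each integration by parts in $x$ gains $\Lambda/(k|\eta-\xi|)$. Hence the transform is negligible, and rapidly decreasing in $\eta$, away from $\operatorname{supp}c$. This proves $E\varphi\in\mathcal W$.

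It remains to compare the far parts at $x\in Z$, for $\varphi$ of the form (11). By (T), the far part of $M\varphi$ may be replaced by its lattice sum. Since $2H-G=\bar G$, the difference of the far parts is then
$$h^2\sum_{w\succ0}\omega_1\bar G(r)\,(J\varphi)(x-w)-h^2\sum_{w\prec0}\omega_1G(r)\,(J\varphi)(x-w). \tag{12}$$
Put $e=w/|w|$ in the first sum and $e=-w/|w|$ in the second. In both sums $e_1\ge0$, and $\nabla_w\Psi$ is within $0.02$ of $-(e+\xi)$, where $\xi\in\mathcal C_1$.

Use a smooth angular partition of unity subordinate to the regions $|e_1|>1/8$ and $|e_1|<1/4$.

In the first region, $|\partial_{w_1}\Psi|\ge1/2-0.02$. Restricting to $w\succ0$ or $w\prec0$ leaves the amplitude smooth. We sum first in $w_1$.

In the second region, $|e_2|\ge0.96$ and $|\xi_2|<0.8$, so $|\partial_{w_2}\Psi|\ge0.1$. We sum first in $w_2$. If $w_1\neq0$, the restriction keeps all of the line or none of it. If $w_1=0$, it keeps a half-line, and the amplitude stays smooth because $\omega_1$ vanishes near 0.

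In both regions, (T) replaces the one-dimensional sum by an integral, which is negligible by integration by parts. The estimates are uniform over $\xi$ and over the $O(1/h)$ lines. Hence (12) is negligible. ∎

*Proof of Proposition 5.* Take any family $g$ with $\|g\|\le1$. By Lemma 7(a),
$$(\mu+M)\mu^{-1}Q_{j0}g=Q_{j0}g+O(1/\Lambda).$$
For $l=1$, define
$$g_0=Q_{j1}g,\qquad\varphi_n=(\mu+M)^{-1}g_n,\qquad g_{n+1}=-E\varphi_n .$$
By Lemmas 6 and 7, these families lie in $\mathcal W$ for each fixed $n$. Since $\mu=\Lambda^2$, (6) gives $\|g_n\|\le C_n\Lambda^{-n}$.

By Lemma 7(b), $(\mu+T)R_j\varphi_n\equiv R_j(g_n-g_{n+1})$. Summing over $n<m$ and using (7) and (8) gives
$$\mathcal I_j(\mu+T)^{-1}R_jg_0\equiv\sum_{n<m}\varphi_n+\mathcal I_j(\mu+T)^{-1}R_jg_m .$$
Apply $\mu+M$. The sum becomes $\sum_{n<m}g_n=g_0+O(1/\Lambda)$. The last term becomes $O(k^P\Lambda^{-m})$ with $P$ independent of $m$. This is $O(1/\Lambda)$ for a sufficiently large fixed $m$.

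Summing over $j$ and $l$ gives $\|(\mu+M)Bg-g\|=O(1/\Lambda)$. Choose $g$, for each $k$, to attain at least half the operator norm. The proposition follows. ∎

**Corollary 8.** *The matrix $W=A_h(z_0)B_h$ satisfies $\|W\|\le C\Lambda$ and $\|W^{-1}\|\le C\Lambda^2$.*

*Proof.* We have
$$B-\mu^{-1}=\sum_j\sum_{l=1}^4\big(\mathcal I_j(\mu+T_{jl})^{-1}R_j-\mu^{-1}\big)Q_{jl}. \tag{13}$$
This operator has a resolved kernel, so $B_h$ is defined. Likewise $\tilde A(z_0)B$ is $1/(2\mu)$ plus an operator with resolved kernel. By Lemma 4, (6) and Proposition 5,
$$c\Lambda^{-2}\|g\|\le\|\tilde A(z_0)Bg\|\le C\Lambda\|g\|.$$
So $\tilde A(z_0)B$ is invertible by the Fredholm alternative. Lemma 1 transfers both bounds to $W$. ∎

## 4. Fast summation and triangular solves

We need a summation algorithm whose cost remains almost linear on arbitrarily thin strips of the grid.

Call a finite multiset $\mathcal Z$ in a fixed bounded part of $\mathbb R^3$ *regular* if there are $m_1,m_2\ge1$ with the following property. For $t\ge1$, every ball of radius $th$ centred in $\mathcal Z$ contains between $c\,n(t)$ and $C\,n(t)$ points, where
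$$n(t)=\min(t,m_1)\min(t,m_2).$$
The set of all nodes is regular, with $m_1=m_2=1/h$. The image under $X_j$ of any $m_1\times m_2$ rectangle in $Z$ is regular, with uniform constants. Note that
$$n(st)\le n(s)\,n(t)\qquad(s,t\ge1). \tag{14}$$

**Lemma 9.** *Let $\mathcal Z$ be regular. Suppose that, on bounded sets,*
$$|\partial^\alpha f(w)|\le C_\alpha k^P(\Lambda/|w|)^{|\alpha|}\quad\text{for all }\alpha.$$
*For every $L'$, there is a matrix on $\mathcal Z$ whose entries are within $k^{-L'}$ of $e^{\pm ik|x-y|}f(x-y)$ and which can be applied in $O(\Lambda^6|\mathcal Z|)$ operations, including set-up.*

*Proof.* We treat the plus sign. Sort the points into dyadic cubes of sides $2^ih$, keeping only occupied cubes.

Pairs of points in equal or adjacent cubes of side $\Lambda^3h$ are summed directly, at cost $O(\Lambda^6|\mathcal Z|)$. Every other pair lies in a unique pair $(\mathsf A_0,\mathsf B_0)$ of non-adjacent cubes of equal side $D\ge\Lambda^3h$ whose parents are adjacent. There are $O(\log k)$ values of $D$. Each cube occurs in $O(1)$ such pairs, and $|x-y|\asymp D$ on $\mathsf A_0\times\mathsf B_0$.

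Consider subcubes $\mathsf A\subset\mathsf A_0$ and $\mathsf B\subset\mathsf B_0$ with sides $a$ and $b$, where
$$ab=Dh,\qquad h\le a\le D/\Lambda^2 .$$
Let $c_{\mathsf B}$ be the centre of $\mathsf B$. For $y\in\mathsf B$, the $x$-derivatives of order $m\ge1$ of $k(|x-y|-|x-c_{\mathsf B}|)$ are $O(kbD^{-m})$. Hence, for $|\alpha|=m$,
$$a^m\big|\partial_x^\alpha\big(e^{ik(|x-y|-|x-c_{\mathsf B}|)}f(x-y)\big)\big|\le C_mk^P\Big(\frac{kab}D+\frac{\Lambda a}D\Big)^m\le C'_mk^P\Lambda^{-m}.$$
So tensor Chebyshev interpolation $\Pi_{\mathsf A}$, with a fixed number $q$ of nodes in each direction, approximates this function on $\mathsf A$ with error $O(k^P\Lambda^{-q})$.

Let $u_{\mathsf B}$ be the field of the sources in $\mathsf B$. For each pair $(\mathsf A,\mathsf B)$ we store approximate values of $u_{\mathsf B}$ at the interpolation nodes of $\mathsf A$.

Start with $a=D/\Lambda^2$, and sum the $O(\Lambda^4)$ sources in $\mathsf B$ directly. Then repeatedly divide $a$ and multiply $b$ by $\Lambda$, using a smaller power of two at the last step if necessary. At the nodes of a new cube $\mathsf A'\subset\mathsf A$, compute
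$$u_{\mathsf B'}(x)\approx\sum_{\mathsf B\subset\mathsf B'}e^{ik|x-c_{\mathsf B}|}\,\Pi_{\mathsf A}\big[e^{-ik|\cdot-c_{\mathsf B}|}u_{\mathsf B}\big](x).$$
When $a=h$, we have $\mathsf B=\mathsf B_0$, and we interpolate in the same way to the $O(1)$ targets in $\mathsf A$.

The procedure is linear. Each source–target interaction passes through $O(1/\gamma)$ interpolations, each of norm at most $C_q$ in the maximum norm. The entrywise error is therefore $O(k^P\Lambda^{-q})$, which is at most $k^{-L'}$ for large fixed $q$.

By regularity, there are $O(|\mathcal Z|/n(D/h))$ occupied cubes of side $D$. Each contains $O(n(D/h)/n(a/h))$ occupied cubes of side $a$. By (14), the total number of pairs $(\mathsf A,\mathsf B)$ for given $D$ and $a$ is at most
$$C|\mathcal Z|\,\frac{n(D/h)}{n(a/h)\,n(b/h)}\le C|\mathcal Z|.$$
Each pair costs $O(\Lambda^4)$ operations. The logarithmic factors are $O(\Lambda)$, so the lemma follows. ∎

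**Lemma 10.** *For every $L'$, the matrices $B_h$, $W$ and their adjoints can be applied with operator-norm error at most $k^{-L'}$ in $O(\Lambda^{12}h^{-2})$ operations.*

*Proof.* We solve $(\mu+T_{j1})v=b$ on a lattice rectangle recursively. Halve its range of $x_1$, or, if it is a single column, its range of $x_2$. Solve on the earlier half, subtract its contribution to the later half, and solve on the later half.

The contribution has kernel $2H=G+\bar G$ and involves only distances $r\ge h$. Multiplying the kernel by $1-\omega(r/h)$ changes none of these entries and makes Lemma 9 applicable on the rectangle. Each of the $O(\log k)$ recursion levels therefore costs $O(\Lambda^6h^{-2})$.

The procedure solves exactly a system $(\mu+\tilde T)v=b$, where $\tilde T$ is $T_{j1}$ with each off-diagonal block replaced by its approximation from Lemma 9. We can make $\|\tilde T-T_{j1}\|$ smaller than any prescribed power of $1/k$. By (7), the same is then true of the error in the inverse. The other directions and the adjoints are treated identically.

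The remaining factors in the Nyström matrix of (13) have kernels $k^2\check q(k(x-y))$ times cutoffs, with $q\in C_c^\infty$. Entries with $|x-y|>\lambda$ are negligible. This leaves $O((\lambda/h)^2)=O(\Lambda^8)$ entries per row. Each value of $\check q$ can be computed with negligible error by a trapezoidal rule of step $\Lambda^{-2}$, in $O(\Lambda^4)$ operations.

Finally, the kernel of $F_\delta$ is a sum of four kernels of the type in Lemma 9, multiplied by 1 or by a component of $\nu(x)$. So Lemma 9 applies to $A_h(z_0)$ and its adjoint. All factors have polynomially bounded norms, so the errors in their products can be made as small as required. ∎

## 5. Proof of the theorem

Choose $\gamma=\min(\varepsilon/30,1/10)$. Choose $p$ so large that Proposition 3 applies and the right side of (4) is at most $k^{-L-1}$.

**Step 1: the damped system.** To solve $Wx=b$, iterate
$$x\leftarrow x+\Lambda^{-3}W^*(b-Wx),$$
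starting from 0. By Corollary 8, the iteration contracts by a factor $1-c\Lambda^{-7}$. After $\Lambda^8$ steps the relative error is negligible.

Using the approximate products of Lemma 10 changes the result by at most a fixed power of $k$ times their error. Since $A_h(z_0)^{-1}=B_hW^{-1}$, we can apply $A_h(z_0)^{-1}$, with error below any prescribed power of $1/k$, in
$$O(\Lambda^{20}h^{-2}) \tag{15}$$
operations.

**Step 2: removing the damping.** Put $z(\zeta)=k+i\Lambda(1-\zeta)$. Then $z(0)=z_0$ and $z(1)=k$, and the disc $|\zeta|\le\varrho$ is mapped onto $\mathbb D$. Expand
$$A_h(z(\zeta))=\sum_{j\ge0}a_j\zeta^j,\qquad A_h(z(\zeta))^{-1}=\sum_{n\ge0}V_n\zeta^n .$$
By (3) and Cauchy's estimate,
$$\|V_n\|\le k^{P_1}\varrho^{-n}. \tag{16}$$

Let $b=Rg$ and $v_n=V_nb$. The Nyström solution is $v=\sum_nv_n$, and
$$a_0v_n=\delta_{n0}\,b-\sum_{j=1}^na_jv_{n-j},\qquad a_0=A_h(z_0). \tag{17}$$
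Take $n_*=\lceil\tau\Lambda^4\rceil$. Then $\varrho^{-n_*}\le e^{-\Lambda/2}$, so the sum of the $v_n$ with $n>n_*$ is negligible.

The matrices $a_j$ are explicit. Put $\pi_j(t)=e^{-t}t^j/j!$, so that $e^{-t(1-\zeta)}=\sum_j\pi_j(t)\zeta^j$. For $j\ge1$, $a_j$ is the Nyström matrix of the kernel
$$\big(1-\omega(r/\delta)\big)\,\Phi_k(r)\Big[\big((ikr-1)\beta-ik\big)\pi_j(\Lambda r)+\Lambda r\beta\,\pi_j'(\Lambda r)\Big].$$
With $\pi_{-1}=0$ we have $\pi_j'=\pi_{j-1}-\pi_j$, so $|\pi_j^{(m)}|\le2^m$ on $[0,\infty)$. After factoring out the components of $\nu(x)$, Lemma 9 therefore applies to $a_j$ uniformly in $j$.

Cauchy's estimate on $|\zeta|=e$ gives $\|a_j\|\le k^Pe^{C\Lambda-j}$. Hence the terms with $j>\Lambda^2$ are negligible in total.

The algorithm runs (17) for $0\le n\le n_*$. It keeps only $j\le\Lambda^2$, uses Lemma 9 for the products and Step 1 for the solves, and sums the resulting vectors $\tilde v_n$.

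**Step 3: accumulated error.** The computed vectors satisfy
$$\sum_{j=0}^na_j\tilde v_{n-j}=\delta_{n0}\,b+e_n,\qquad\|e_n\|\le k^{-L'}\Big(\|b\|+\max_{j<n}\|\tilde v_j\|\Big),$$
where $L'$ can be made as large as we wish. Multiplying the generating series by $A_h(z(\zeta))^{-1}$ gives
$$\tilde v_n-v_n=\sum_{j\le n}V_{n-j}e_j .$$
The number $n_*$ is polynomially bounded. For large $L'$, induction and (16) therefore give $\|\tilde v_n\|\le2k^{P_1}\|b\|$. It follows that
$$\Big\|\sum_{n\le n_*}(\tilde v_n-v_n)\Big\|\le3(n_*+1)^2k^{2P_1-L'}\|b\|.$$

Thus $\tilde v=\sum_{n\le n_*}\tilde v_n$ approximates $v$ to any prescribed power of $1/k$. By (4), the interpolant $2(g-F_\delta R^*\tilde v)$ is within $2k^{-L-1}$ of $\varphi$ on $\Gamma$. One more application of Lemma 9 evaluates it at all nodes with total error at most $k^{-L}$. Increasing $p$ and $L'$ makes these nodal errors smaller than any prescribed power, so the interpolant of the output has the required accuracy too.

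**Step 4: cost.** There are $O(\tau\Lambda^4)$ steps in (17). Each uses $\Lambda^2$ fast products and one damped solve, and (15) dominates the cost. The total is
$$O(\tau\Lambda^{24}h^{-2})=O(\tau k^2\Lambda^{30})=O(\tau k^{2+\varepsilon}).$$
Only the last $\Lambda^2$ vectors and the running sum are kept between steps, so the memory is $O(k^{2+\varepsilon})$.

**Step 5: the Brakhage–Werner equation.** Its operator is the transpose $A(z)^t$, whose inverse has the same norm as $A(z)^{-1}$. Lemma 2 holds for the transposed kernel, so (5) and Step 3 of Proposition 3 apply unchanged.

Its Nyström matrix is the transpose of $A_h(z)$ for the bilinear form $\sum\sigma_iu_iv_i$, and
$$(A_h(z_0)^t)^{-1}=(W^t)^{-1}B_h^t .$$
Steps 1–4 therefore apply with transposed matrices. ∎
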